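\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\AdS}{\mathrm{AdS}}
\newcommand{\tp}[1]{{}^{t}\!#1}

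\title[Zariski-Dense Compact Anti-de Sitter Quotients]{Zariski-Dense Compact Quotients of Five-Dimensional Anti-de Sitter Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kannaka and Kobayashi determined, for the known homogeneous spaces of simple Lie groups with standard compact quotients, when such a quotient can be deformed into a Zariski-dense one.
We ask: do the remaining spaces have Zariski-dense cocompact discontinuous groups of some other origin?

We show that the anti-de Sitter space $SO(4,2)/SO(4,1)$ does.
This enlarges their list and disproves, in dimension five, the conjecture going back to Zeghib that compact anti-de Sitter manifolds of dimension greater than three are standard.
Our groups are fundamental groups of complex projective surfaces. They form four commensurability classes, and none of them is commensurable with a cocompact lattice of a reductive Lie group.
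We also obtain a Zariski-dense cocompact discontinuous group for the group manifold $SO_0(4,2)$.
\end{abstract}

\maketitle

\section{Standard and Nonstandard Compact Quotients}

Let $G\supset H$ be real reductive algebraic groups, and let $X=G/H$.
By a \emph{discontinuous group} for $X$ we mean a discrete subgroup $\Gamma$ of $G$ whose action on $X$ is free and properly discontinuous.
We call $\Gamma$ \emph{cocompact} if the manifold $X_\Gamma:=\Gamma\backslash X$ is compact.
This paper is about the following problem.

\begin{problem}
For which $X$ is there a cocompact discontinuous group that is Zariski-dense in $G$?
\end{problem}

When $H$ is noncompact, lattices of $G$ are too large to act properly on $X$. The basic examples come instead from lattices of smaller groups.

\begin{definition}[{\cite[Def.~1.4]{KasselKobayashi}}]
A discontinuous group for $X$ is \emph{standard} if it lies in a closed reductive subgroup $L$ of $G$ whose action on $X$ is proper.
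\end{definition}

A standard cocompact discontinuous group is a cocompact lattice of $L$. It is not Zariski-dense when $G$ is simple and $H$ is noncompact.
In some cases a small deformation of it is Zariski-dense and still acts properly \cite{Kassel12,KKlong,KK}.

The model case is the anti-de Sitter space
\[
\AdS^{2n+1}=SO(2n,2)/SO(2n,1)=\{v\in\R^{2n,2}:\langle v,v\rangle=-1\},
\]
a Lorentzian manifold of constant curvature $-1$.
Kulkarni \cite{Kulkarni} observed that $U(n,1)$ acts properly and transitively on it, so that standard compact quotients exist for every $n$.
For $n=1$ the group $SO(2,2)$ is not simple, and there are many nonstandard compact quotients \cite{Goldman,Kobayashi98,Salein}.
For $n\ge2$, Zeghib \cite{Zeghib} asked whether Kulkarni's examples are the only ones. The expected answer has been the following.

\begin{conjecture}[{see \cite[Question~2.1]{Questions}}]\label{conj}
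For $n\ge 2$, every cocompact discontinuous group for $\AdS^{2n+1}$ is conjugate to a lattice of $U(n,1)$.
\end{conjecture}

Two results support this conjecture.
Zeghib proved it for groups that are not Zariski-dense, and the standard quotients have no small nonstandard deformations (see \cite[Sect.~2.2]{Questions} and \cite[Sect.~4]{KK}).

\section{Existence Results}

Kannaka and Kobayashi \cite{KK} study the triples $(G,H,L)$ of their table, in which $L$ acts properly and cocompactly on $G/H$. We use their numbering of the cases.
Part (2) of their main theorem reads as follows.

\begin{fact}[{\cite[Thm.~3.2]{KK}}]\label{fact:KK}
Some torsion-free cocompact lattice of $L$ deforms into a nonstandard discontinuous group for $X$ if and only if some such lattice deforms into a Zariski-dense one. This happens exactly in Cases 1'-2, 2-2, 3, 4-2, 4', 5-2, 7', 10, 11 and 12'.
\end{fact}

It is natural to ask for a global version of this classification.

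\begin{question}\label{question}
Does the list in Fact~\ref{fact:KK} stay the same if one allows all cocompact discontinuous groups for $X$, and not only deformations of standard ones?
\end{question}

The list omits Case~1, which is $SU(2n,2)/Sp(n,1)$, and Case~4-1, which is $\AdS^{2n+1}$ with $n\ge2$.
The first members of these two series are the same manifold
\[
\AdS^5=SU(2,2)/Sp(1,1)=SO(4,2)/SO(4,1),
\]
through the double covering $SU(2,2)\to SO_0(4,2)$.
Our main result answers Question~\ref{question} in the negative.

\begin{theorem}\label{thm:main}
For each $k\in\{9,12,15,24\}$ there are an aspherical smooth complex projective surface $M_k$ and a subgroup $\Gamma_k\simeq\pi_1(M_k)$ of $SU(2,2)$ with the following properties.
\begin{enumerate}
\item[(1)] $\Gamma_k$ is a cocompact discontinuous group for $\AdS^5$. The quotient is a circle bundle over $M_k$ whose fibers are timelike geodesics.
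\item[(2)] $\Gamma_k$ is Zariski-dense in $SU(2,2)$.
\item[(3)] No finite-index subgroup of $\Gamma_k$ is isomorphic to a cocompact lattice of a linear reductive Lie group. Moreover, the four groups $\Gamma_k$ are pairwise noncommensurable as abstract groups.
\end{enumerate}
\end{theorem}

By (1), $\Gamma_k$ maps injectively into $SO(4,2)$.
By (3), it cannot be reached from a standard group by a deformation of any size, so there is no conflict with Fact~\ref{fact:KK}.

\begin{corollary}
Zariski-dense cocompact discontinuous groups exist in Case~1 with $n=1$ and in Case~4-1 with $n=2$, in addition to the cases of Fact~\ref{fact:KK}.
In particular, Conjecture~\ref{conj} is false for $n=2$.
\end{corollary}

Kannaka and Kobayashi also consider the group manifolds $(G\times G)/\Delta(G)$ attached to their triples. For $G$ simple they find no Zariski-dense deformation of the standard groups $\Gamma_L\times\Gamma_H$ \cite[Sect.~1]{KKlong}. Here too the global answer is different.

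\begin{corollary}\label{cor:group}
For $G=SO_0(4,2)$, the space $(G\times G)/\Delta(G)$ has a cocompact discontinuous group that is Zariski-dense in $G\times G$.
\end{corollary}

\begin{remark}
The closest earlier results are the following.
\newline\noindent (1).
Salein \cite{Salein} found compact quotients of $\AdS^3$ that are not deformations of standard ones.
\newline\noindent (2).
Lee--Marquis \cite{LeeMarquis} and Monclair--Schlenker--Tholozan \cite{MST} found cocompact discontinuous groups for $SO(2n,2)/U(n,1)$ that are not lattices. This is Case~3, which already appears in Fact~\ref{fact:KK}.
\newline\noindent (3).
Kassel--Tholozan \cite[Thm.~1.11]{KT} characterize cocompact discontinuous groups for $\AdS^{2n+1}$, $n\ge 2$, by an Anosov property. Their theorem shows that the groups $\Gamma_k$ are word hyperbolic and Anosov.
\end{remark}

\begin{remark}
We do not settle Conjecture~\ref{conj} for $n\ge3$. Our construction uses the isomorphism $\mathfrak{su}(2,2)\simeq\mathfrak{so}(4,2)$.
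We also do not know whether infinitely many commensurability classes of nonstandard groups occur for $\AdS^5$.
\end{remark}

The proof of Theorem~\ref{thm:main} has two parts.
Section~\ref{sec:criterion} shows that a projective surface satisfying a certain equality of Chern numbers gives a compact quotient of $\AdS^5$.
Section~\ref{sec:surfaces} constructs such surfaces.
We finish the proofs in Section~\ref{sec:end}.

\section{Uniformization Criterion}\label{sec:criterion}

Let $M$ be a connected smooth complex projective surface. We write $T$, $\Omega$ and $K$ for its tangent, cotangent and canonical bundles, and $c_2$ for its Euler number.
If $A$ is a line bundle and $q$ is a section of $S^2\Omega\otimes A^{-1}$, then $\det q$ is a section of $(K\otimes A^{-1})^{\otimes2}$.

\begin{theorem}\label{thm:criterion}
Suppose that $K$ is ample and that $q\in H^0(M,S^2\Omega\otimes A^{-1})$. Assume:
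\begin{enumerate}
\item[(a)] $\det q$ vanishes somewhere, but not identically;
\item[(b)] $(3A-K)\cdot K>0$;
\item[(c)] $(3A-K)^2=8\,(3c_2-K^2)$.
\end{enumerate}
Then, after $M$ is replaced by a finite \'etale cover, there is an injective homomorphism $\rho\colon\pi_1(M)\to SU(2,2)$ whose image is a Zariski-dense cocompact discontinuous group for $\AdS^5$.
The quotient is a circle bundle over $M$ with timelike geodesic fibers, and $M$ is aspherical.
\end{theorem}

The hypotheses pass to connected finite \'etale covers.
The proof follows the pattern of Simpson's uniformization of ball quotients by the Higgs bundle $\cO\oplus T$ \cite{Simpson88}, with one more summand.
Over Riemann surfaces, Higgs bundles have been used to construct geometric structures on sphere bundles by Alessandrini--Li \cite{AL} (for $\AdS^3$) and by Collier--Tholozan--Toulisse \cite{CTT}, and to prove Anosov properties by Filip \cite{Filip}.
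The use of the maximum principle below is also modeled on that case; see \cite{DaiLi}.

\subsection*{A flat bundle}
A \emph{Higgs bundle} is a holomorphic vector bundle $\cE$ with a holomorphic $\operatorname{End}(\cE)$-valued $1$-form $\theta$ such that $\theta\wedge\theta=0$.
It is \emph{stable} if every $\theta$-invariant subsheaf of positive rank less than $\operatorname{rank}\cE$ has smaller slope than $\cE$. All degrees are taken with respect to $K$.
We use the following results.

\begin{fact}\label{fact:Simpson}
Let $(\cE,\theta)$ be a stable Higgs bundle of rank $r$ on $M$ with $2r\,c_2(\cE)=(r-1)\,c_1(\cE)^2$.
Suppose that $\cE=\bigoplus_i\cE_i$ holomorphically, with $\theta(\cE_i)\subset\cE_{i+1}\otimes\Omega$.
\newline\noindent {\rm(1)} {\rm(\cite[Thm.~1, Prop.~3.4, Sect.~8]{Simpson88})}.
There is a Hermitian metric $h$, with the $\cE_i$ mutually orthogonal, such that the curvature of $D=\nabla+\theta+\theta^*$ is $\eta\cdot\mathrm{id}$ for a $2$-form $\eta$. Here $\nabla$ is the Chern connection of $h$.
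\newline\noindent {\rm(2)} {\rm(\cite[Lem.~1.2, Thm.~1]{Simpson92})}.
If $D$ is flat, its holonomy is semisimple. A section of a tensor bundle of $\cE$ is then $D$-parallel if and only if it is holomorphic and annihilated by $\theta$.
\end{fact}

We set
\[
\cE=\cE_0\oplus\cE_1\oplus\cE_2=\cO\oplus T\oplus A^{-1},
\qquad
\theta(\xi)(f,\zeta,s)=(0,\,f\xi,\,q(\xi,\zeta)).
\]
The symmetry of $q$ gives $\theta\wedge\theta=0$.

\begin{lemma}\label{lem:stable}
$(\cE,\theta)$ is stable, and $8c_2(\cE)=3c_1(\cE)^2$.
\end{lemma}

\begin{proof}
Put $\kappa=K^2$ and $a=A\cdot K$. Then $3a>\kappa>0$ by (b), and the slope of $\cE$ is $-(\kappa+a)/4$.
The bundle $T$ is semistable, because $M$ has a K\"ahler--Einstein metric (Aubin and Yau \cite{Yau}; see \cite[Ch.~V]{SKobayashi}).

Let $\cF\subset\cE$ be a $\theta$-invariant subsheaf of rank $1$, $2$ or $3$.
Let $\cF_i\subset\cE_i$ be its graded pieces for the filtration $\cE\supset\cE_1\oplus\cE_2\supset\cE_2$. Their ranks and degrees add up to those of $\cF$, and $\theta(\cF_i)\subset\cF_{i+1}\otimes\Omega$.
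If $\cF_0\ne0$, then $\cF_1$ has rank $2$. If $\cF_1\neq0$, then $\cF_2\ne0$, since $q$ is generically nondegenerate.
Hence $\cF_0=0$ and $\cF_2\neq0$.
With $j=\operatorname{rank}\cF_1$, the slope of $\cF$ is at most $-(j\kappa/2+a)/(j+1)$.
This is less than the slope of $\cE$ exactly when $(j-1)\kappa+(3-j)a>0$, which holds for $j=0,1,2$.

Finally, $c_1(\cE)=-K-A$ and $c_2(\cE)=c_2+K\cdot A$. Therefore
\[
3\bigl(8c_2(\cE)-3c_1(\cE)^2\bigr)=8(3c_2-K^2)-(3A-K)^2=0. \qedhere
\]
\end{proof}

Let $h$ and $D$ be given by Fact~\ref{fact:Simpson}~(1).
The connection $D$ preserves the Hermitian form of signature $(2,2)$ that equals $h$ on $\cE_0\oplus\cE_2$ and $-h$ on $\cE_1$.
It is projectively flat, with holonomy in $PU(2,2)$.

We may arrange that $D$ is flat.
The inverse image of the holonomy group in $SU(2,2)$ is finitely generated. By Selberg's lemma it has a torsion-free subgroup of finite index, which meets the center trivially.
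So, after passing to a finite \'etale cover, the holonomy lifts to a homomorphism $\rho\colon\pi_1(M)\to SU(2,2)$.
The flat bundle defined by $\rho$ has the same flat projectivization as $\cE$. Hence it is $\cE\otimes\Lambda$, where $\Lambda$ is a Hermitian line bundle with a unitary connection of curvature $-\eta$.
The part of $D^2$ that preserves the grading gives
\begin{equation}\label{eq:Hitchin}
\nabla^2+\theta\wedge\theta^*+\theta^*\wedge\theta=\eta\cdot\mathrm{id}.
\end{equation}
Thus $\eta$ has type $(1,1)$, and $\Lambda$ is holomorphic.
From now on we replace each $\cE_i$ by $\cE_i\otimes\Lambda$. The Higgs bundle is still stable, we have $\eta=0$, and $D$ has holonomy $\rho$.

\subsection*{A pointwise estimate}
Choose local unitary frames of the $\cE_i$.
The component $\cE_0\to\cE_1$ of $\theta$ is a column $\alpha=\tp{(\alpha_1,\alpha_2)}$ of $(1,0)$-forms, and these form a coframe.
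The component $\cE_1\to\cE_2$ is a row $\beta=(\beta_1,\beta_2)$.
We have $\tp{\beta}=Q\alpha$, where $Q$ is a symmetric matrix representing $q$. The function $|\det Q|$ does not depend on the frames.

\begin{proposition}\label{prop:max}
$|\det Q|<1$ everywhere on $M$.
\end{proposition}

\begin{proof}
Put
\[
\omega_1=\sqrt{-1}\sum_j\alpha_j\wedge\bar\alpha_j,\qquad
\omega_2=\sqrt{-1}\sum_j\beta_j\wedge\bar\beta_j.
\]
The form $\omega_1$ is positive definite.
By \eqref{eq:Hitchin}, the forms $\sqrt{-1}\,\nabla^2$ of the line bundles $\cE_0$, $\det\cE_1$ and $\cE_2$ are $\omega_1$, $\omega_2-\omega_1$ and $-\omega_2$, respectively.
Now $\det q$ is a holomorphic section of
\[
(K\otimes A^{-1})^{\otimes2}=\bigl(\cE_0\otimes\cE_2\otimes(\det\cE_1)^{-1}\bigr)^{\otimes2},
\]
and its norm is $|\det Q|$. The curvature form of this line bundle is $4(\omega_1-\omega_2)$.
On the connected open set $U=\{\det q\ne0\}$, the function $u=\log|\det Q|$ therefore satisfies
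\[
\sqrt{-1}\,\partial\bar\partial u=2(\omega_2-\omega_1).
\]
Taking the trace with respect to $\omega_1$, and using $\sum|Q_{ij}|^2\ge2|\det Q|$, we get
\[
\operatorname{tr}_{\omega_1}\bigl(\sqrt{-1}\,\partial\bar\partial u\bigr)
=2\Bigl(\sum_{i,j}|Q_{ij}|^2-2\Bigr)\ge4(e^u-1)\ge4u .
\]
By (a), the set $M\smallsetminus U$ is nonempty and $u$ tends to $-\infty$ near it. So $u$ is nonconstant and attains its maximum in $U$.
By Hopf's strong maximum principle, a nonconstant solution of this inequality cannot attain a nonnegative maximum. Hence $u<0$.
\end{proof}

\subsection*{The anti-de Sitter structure}
We recall the double covering $SU(2,2)\to SO_0(4,2)$.
For $W=\C^{2,2}$, the space $\bigwedge^2W$ has an $SU(2,2)$-invariant real form. With minus the induced Hermitian form, this real form is $\R^{4,2}$.
Let $W=W_+\oplus W_-$ be an orthogonal decomposition into a positive and a negative plane.
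Then $\bigwedge^2W_+\oplus\bigwedge^2W_-$ is the complexification of a negative definite plane $P\subset\R^{4,2}$, and $W_+\wedge W_-$ is the complexification of $P^\perp$.

On the universal cover $\widetilde M$ we trivialize $(\cE,D)$ as $\widetilde M\times W$.
The decomposition $W_+=\cE_0\oplus\cE_2$, $W_-=\cE_1$ gives a $\rho$-equivariant family of negative definite planes $P(x)$, $x\in\widetilde M$.

\begin{lemma}\label{lem:injective}
Let $\xi$ be a nonzero real tangent vector at $x$. Then the element $Y=(\theta+\theta^*)(\xi)$ of $\mathfrak{su}(2,2)$ maps $P(x)$ injectively into $P(x)^\perp$.
\end{lemma}

\begin{proof}
The operator $Y$ is self-adjoint for $h$ and exchanges $W_+$ and $W_-$.
The matrix of $Y\colon W_+\to W_-$ has columns $a$ and $\overline{Qa}$, where $a=\alpha(\xi)\ne0$.

We claim that its singular values $s_1,s_2$ are distinct.
Otherwise the two columns are orthogonal and have the same length, that is, $\tp{a}\,Qa=0$ and $|Qa|=|a|$.
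The first equation gives $Qa=\lambda Ja$ for some $\lambda\in\C$, where $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
So $\lambda$ is an eigenvalue of $J^{-1}Q$, a matrix of trace zero and determinant $\det Q$.
By Proposition~\ref{prop:max}, $|\lambda|^2=|\det Q|<1$. This contradicts $|Qa|=|a|$.

Choose unitary bases $w_1,w_2$ of $W_+$ and $w_3,w_4$ of $W_-$ with $Yw_1=s_1w_3$ and $Yw_2=s_2w_4$. Then $Yw_3=s_1w_1$ and $Yw_4=s_2w_2$, so
\begin{align*}
Y(w_1\wedge w_2)&=s_1\,w_3\wedge w_2+s_2\,w_1\wedge w_4,\\
Y(w_3\wedge w_4)&=s_2\,w_3\wedge w_2+s_1\,w_1\wedge w_4.
\end{align*}
These vectors lie in $W_+\wedge W_-$, and they are independent because $s_1^2\ne s_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
\emph{Proper discontinuity and cocompactness.}
Consider the circle bundle
\[
N=\{(x,v):x\in\widetilde M,\ v\in P(x),\ \langle v,v\rangle=-1\}
\]
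over $\widetilde M$, and the $\rho$-equivariant map $\delta\colon N\to\AdS^5$ given by $\delta(x,v)=v$.
Let $(x(t),v(t))$ be a curve in $N$ with $x'(0)=\xi$. Then
\[
v'(0)=\nabla_\xi v+Yv,\qquad \nabla_\xi v\in P(x),\quad Yv\in P(x)^\perp .
\]
If $v'(0)=0$, then $Yv=0$, so $\xi=0$ by Lemma~\ref{lem:injective}. Thus $\delta$ is an immersion. Since $\dim N=5$, it is a local diffeomorphism.

The pulled-back metric makes the closed manifold $\pi_1(M)\backslash N$ a Lorentzian manifold of constant curvature.
By Klingler's theorem \cite{Klingler}, every such closed manifold is geodesically complete.
So $N$ is complete, and the local isometry $\delta$ is a covering map \cite[Cor.~7.29]{ONeill}.
It maps the fiber over $x$ diffeomorphically onto the timelike geodesic $P(x)\cap\AdS^5$, which is a deformation retract of $\AdS^5\simeq S^1\times\R^4$.
Hence $\delta$ is surjective on fundamental groups, and so it is a diffeomorphism.

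The action of $\pi_1(M)$ on $N$ is free, properly discontinuous and cocompact. The same is therefore true of its action on $\AdS^5$ through $\rho$. In particular, $\rho$ is injective with discrete image.
The inclusion of a fiber into $N$ is a homotopy equivalence, so $\widetilde M$ is contractible.

\emph{Zariski density.}
Let $Z$ be the Zariski closure of $\rho(\pi_1(M))$ in $SL(4,\C)$, which is the complexification of $SU(2,2)$. We must show that $Z=SL(4,\C)$.
We may pass to a finite \'etale cover for which $Z$ is connected, since Lemma~\ref{lem:stable} applies to that cover as well.
A stable Higgs bundle has only scalar endomorphisms, so $Z$ is irreducible by Fact~\ref{fact:Simpson}~(2).
The connected irreducible proper algebraic subgroups of $SL(4,\C)$ are, up to conjugacy, the symplectic group, $SO(4,\C)$, and the image of $SL(2,\C)$ in $S^3\C^2$.
Each of them preserves a nondegenerate bilinear form.

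Suppose that $\cE$ carries a parallel nondegenerate bilinear form $b$. By Fact~\ref{fact:Simpson}~(2),
\[
b(\theta(\xi)s,s')+b(s,\theta(\xi)s')=0\qquad\text{for all }\xi,s,s'.
\]
At every point, the common kernel of the $\theta(\xi)$ is then the $b$-orthogonal of the sum of their images. The dimensions of these two spaces add up to $4$.
But at a zero of $\det q$, the form $q$ has rank $j\in\{0,1\}$, and the two dimensions are $3-j$ and $2+j$. This contradiction completes the proof.
\end{proof}

\section{Branched Covering Construction}\label{sec:surfaces}

We now construct surfaces that satisfy the hypotheses of Theorem~\ref{thm:criterion}.
They are branched over the complete quadrilateral, like the ball quotients of Deligne--Mostow \cite{DM} and of Hirzebruch (see \cite{BHH}), but with other weights.
The weights and the tensor \eqref{eq:q} were suggested by Appell's hypergeometric system $F_2$ and the conformal structure attached to it by Sasaki--Yoshida \cite{SY}. No property of that system is used in the proofs.

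Let $(x,y)$ be affine coordinates on $\PP^2$. Let $S$ be the blow-up of $\PP^2$ at the four vertices $o_1,\dots,o_4$ of the square $(\pm1,\pm1)$.
This is a del Pezzo surface, so $-K_S$ is ample.
Let $e_j$ be the exceptional curve over $o_j$, and let $\ell_{ij}$ be the strict transform of the line $o_io_j$.
Four of the $\ell_{ij}$ are \emph{sides} ($x=\pm1$ and $y=\pm1$), and two are \emph{diagonals} ($x=\pm y$).
Let $R$, $B$ and $E$ be the sums of the sides, the diagonals and the exceptional curves, respectively.
If $\ell$ is the class of a line, then
\begin{equation}\label{eq:classes}
\begin{gathered}
R\sim4\ell-2E,\qquad B\sim2\ell-E,\qquad K_S\sim-3\ell+E,\\
\ell^2=1,\qquad \ell\cdot E=0,\qquad E^2=-4 .
\end{gathered}
\end{equation}

The divisor $R+B+E$ has normal crossings, and each of its ten components contains three double points.
There are fifteen double points: two on a pair of sides, one on the pair of diagonals, eight on a side and an exceptional curve, and four on a diagonal and an exceptional curve.

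We give \emph{weight} $3$ to the sides, $m$ to the diagonals and $k$ to the exceptional curves, where $(m,k)$ is taken from Table~\ref{table}. In each case
\begin{equation}\label{eq:mk}
\frac1m+\frac2k=\frac13,
\end{equation}
and $k$ equals $k_0$ or $2k_0$, where $k_0=\operatorname{lcm}(3,m)$.

\begin{table}[htb]
\begin{tabular}{c|c|c|c}
$m$ & $k$ & $k_0$ & $K^2/c_2$\\ \hline
$9$ & $9$ & $9$ & $133/47$\\
$6$ & $12$ & $6$ & $55/19$\\
$5$ & $15$ & $15$ & $325/111$\\
$4$ & $24$ & $12$ & $187/63$
\end{tabular}
\caption{The weights, and the Chern ratios of the resulting surfaces}
\label{table}
\end{table}

\begin{proposition}\label{prop:cover}
There are a connected smooth projective surface $M$ and a finite morphism $\pi\colon M\to S$ with the following property.
In suitable local coordinates, $\pi$ has the form $(z_1,z_2)\mapsto(z_1^{a_1},z_2^{a_2})$. Here $a_i$ is the weight of the $i$-th coordinate curve in $S$ if that curve lies in $R+B+E$, and $a_i=1$ otherwise.
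\end{proposition}

\begin{proof}
We first construct a cover with $k_0$ in place of $k$.
For $1\le i\le4$, let $p_i\colon S\to\PP^1$ be the pencil of lines through $o_i$. Let $p_0$ be the pencil of conics through all four points.
Each pencil has three singular fibers, and these are reduced. For $p_i$ they are $\ell_{ij}+e_j$ with $j\ne i$. For $p_0$ they are $\ell_{ij}+\ell_{st}$ with $\{i,j,s,t\}=\{1,2,3,4\}$.
Let $w_{ij}$ be the weight of $\ell_{ij}$, so that $w_{ij}=w_{st}$. Label each singular fiber with the weight of a line that it contains.
For all five pencils the labels are $3,3,m$. We normalize the pencils so that their labeled critical values agree.

Let $C\to\PP^1$ be a connected finite Galois cover, with group $\Phi$, branched exactly over these three values with orders $3,3,m$.
It is given by a torsion-free normal subgroup of finite index in the hyperbolic triangle group $(3,3,m)$, and $C$ has genus at least $2$.
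Put $S^\circ=S\smallsetminus(R+B+E)$. The five pencils define a homomorphism $\pi_1(S^\circ)\to\Phi^5$.
Let $M_0$ be the normalization of $S$ in the cover of $S^\circ$ defined by its kernel. The five pencils lift to morphisms $M_0\to C$.

Near a double point, the local fundamental group of $S^\circ$ is $\Z^2$, generated by the meridians of the two branches. We compute when $(a,b)\in\Z^2$ lies in the kernel.
\begin{itemize}
\item At $\ell_{ij}\cap\ell_{st}$, the pencils $p_i,p_j$ require $w_{ij}\mid a$, the pencils $p_s,p_t$ require $w_{st}\mid b$, and $p_0$ requires $w_{ij}\mid a+b$. The kernel is $w_{ij}\Z\times w_{st}\Z$.
\item At $\ell_{ij}\cap e_j$, the pencils $p_0,p_j$ require $w_{ij}\mid a$, the pencil $p_i$ requires $w_{ij}\mid a+b$, and $p_s,p_t$ require $w_{sj}\mid b$ and $w_{tj}\mid b$. The kernel is $w_{ij}\Z\times k_0\Z$.
\end{itemize}
Hence $M_0$ is smooth and has the required local form for the weights $3,m,k_0$. If $k=k_0$, we take $M=M_0$.

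Suppose that $k=2k_0$. Let $E_0\subset M_0$ be the reduced inverse image of $E$; it is a smooth curve.
The fibers of $p_i$ and $p_0$ have classes $\ell-e_i$ and $2\ell-E$, and
\[
E\sim\sum_{i=1}^4(\ell-e_i)-2(2\ell-E).
\]
So $\cO(k_0E_0)$ is a tensor product of line bundles pulled back from $C$ by the five morphisms $M_0\to C$.
Let $C'\to C$ be a connected \'etale cover of degree $2k_0$. The pullback to $C'$ of any line bundle on $C$ has degree divisible by $2k_0$, and so has a $2k_0$-th root.
Let $M_1$ be a connected component of $M_0\times_{C^5}(C')^5$. It is \'etale over $M_0$, and on it the pullback of $\cO(k_0E_0)$ equals $\mathcal{N}^{\otimes2k_0}$ for some line bundle $\mathcal N$.
The torsion bundle $\cO(E_0)\otimes\mathcal N^{-2}$ becomes trivial on a further finite \'etale cover $M_2$.
There is therefore a double cover $M\to M_2$ branched exactly along the inverse image of $E_0$. This $M$ has the required properties.
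\end{proof}

Let $\bar R$, $\bar B$ and $\bar E$ be the reduced inverse images of $R$, $B$ and $E$ in $M$. Let $\ell_\infty\subset S$ be the line at infinity.
Since $m$ divides $k$, we may define a divisor $A$ and a rational symmetric differential $q$ on $M$ by
\begin{gather}
A=(m-1)\bar B+\Bigl(k-1-\frac km\Bigr)\bar E-\pi^*\ell_\infty,\label{eq:A}\\
q=\pi^*\Bigl(\frac{dx^2}{1-x^2}-\frac{dy^2}{1-y^2}\Bigr).\label{eq:q}
\end{gather}

\begin{proposition}\label{prop:q}
The tensor $q$ is a holomorphic section of $S^2\Omega\otimes\cO(-A)$, and it satisfies condition {\rm(a)} of Theorem~\ref{thm:criterion}.
\end{proposition}

\begin{proof}
By Hartogs' theorem, the first assertion follows if the order of $q$ along every prime divisor is at least the coefficient of that divisor in $A$.
This is clear for divisors not lying over $R$, $B$, $E$ or $\ell_\infty$.
The tensor is invariant under changes of sign of $x$ and $y$, and changes sign when $x$ and $y$ are exchanged. So it suffices to consider a general point in each of the following four cases.

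\emph{The side $x=1$.} We have local coordinates $(z,y)$ with $x=1-z^3$, and
\begin{equation}\label{eq:side}
q=\frac{9z\,dz^2}{2-z^3}-\frac{dy^2}{1-y^2}.
\end{equation}
This is holomorphic.

\emph{The diagonal $x=y$.} We have local coordinates $(z,y)$ with $x=y+z^m$, and
\[
q=\frac{(dx-dy)(dx+dy)}{1-x^2}+\frac{(x-y)(x+y)\,dy^2}{(1-x^2)(1-y^2)}.
\]
This is divisible by $z^{m-1}$.

\emph{The exceptional curve over $(1,1)$.} We have local coordinates $(z,w)$ with $x=1-z^k$ and $y=1-z^kw$, and
\[
q=z^{k-2}\Bigl(\frac{k^2dz^2}{2-z^k}-\frac{(kw\,dz+z\,dw)^2}{w(2-z^kw)}\Bigr).
\]
The order is at least $k-2\ge k-1-k/m$.

\emph{The line at infinity.} Here $\pi$ is \'etale. With $x=1/z$ and $y=w/z$,
\[
q=\frac{dz^2}{z^2(z^2-1)}-\frac{(w\,dz-z\,dw)^2}{z^2(z^2-w^2)}.
\]
Both fractions have leading term $-dz^2/z^2$, so $q$ has at most a simple pole.

Finally, a general point of $\bar R$ lies outside the support of $A$. By \eqref{eq:side}, $\det q$ vanishes along $\bar R$ but not identically.
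\end{proof}

\begin{proposition}\label{prop:Chern}
The canonical bundle $K$ of $M$ is ample, and conditions {\rm(b)} and {\rm(c)} of Theorem~\ref{thm:criterion} hold. With $d=\deg\pi$,
\begin{equation}\label{eq:Chern}
K^2=d\Bigl(1+\frac8k-\frac{20}{k^2}\Bigr),\qquad
3c_2=d\Bigl(1+\frac8k-\frac{12}{k^2}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
We compute with rational divisor classes. By the ramification formula, \eqref{eq:classes} and \eqref{eq:mk},
\begin{align*}
K&=\pi^*\Bigl(K_S+\frac23R+\Bigl(1-\frac1m\Bigr)B+\Bigl(1-\frac1k\Bigr)E\Bigr)\\
&=\pi^*\Bigl(\Bigl(1+\frac4k\Bigr)\ell-\frac3kE\Bigr)
=\pi^*\Bigl(\frac3k(-K_S)+\Bigl(1-\frac5k\Bigr)\ell\Bigr).
\end{align*}
Since $-K_S$ is ample, $\ell$ is nef and $k>5$, the class $K$ is ample. We also get $K^2=d\bigl((1+4/k)^2-36/k^2\bigr)$, which is the first formula of \eqref{eq:Chern}.

Next we compute the Euler number by strata.
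The surface $S^\circ$ has Euler number $7-(10\cdot2-15)=2$. Each of the ten curves, with its double points removed, has Euler number $-1$.
A point has $d$, $d/a$ or $d/(ab)$ preimages according as it lies in $S^\circ$, on exactly one curve of weight $a$, or on two curves of weights $a$ and $b$. Hence
\[
\frac{c_2}{d}=2-\Bigl(\frac43+\frac2m+\frac4k\Bigr)+\Bigl(\frac29+\frac1{m^2}+\frac8{3k}+\frac4{mk}\Bigr).
\]
By \eqref{eq:mk}, the first bracket equals $2$ and the second equals $\frac13+\frac8{3k}-\frac4{k^2}$. This proves \eqref{eq:Chern}, and so $3c_2-K^2=8d/k^2$.

Finally, \eqref{eq:A} gives
\begin{align*}
A&=\pi^*\Bigl(\Bigl(1-\frac1m\Bigr)B+\Bigl(1-\frac1k-\frac1m\Bigr)E-\ell\Bigr)\\
&=\pi^*\Bigl(\Bigl(\frac13+\frac4k\Bigr)\ell-\frac1kE\Bigr).
\end{align*}
Therefore $3A-K=\frac8k\,\pi^*\ell$. It follows that $(3A-K)\cdot K>0$ and
\[
(3A-K)^2=\frac{64d}{k^2}=8(3c_2-K^2). \qedhere
\]
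\end{proof}

\section{Comparison with Lattices and Group Manifolds}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:cover}, \ref{prop:q} and~\ref{prop:Chern}, Theorem~\ref{thm:criterion} applies to $M$. Let $M_k$ be the resulting finite \'etale cover, and put $\Gamma_k=\rho(\pi_1(M_k))$. This proves (1) and (2).

For (3), let $\chi=c_2$ and $\sigma=(K^2-2c_2)/3$ be the Euler number and the signature of $M_k$. By \eqref{eq:Chern}, $\chi>0$ and
\[
\frac{\sigma}{\chi}=\frac13-\frac{8}{k^2+8k-12}.
\]
These four numbers are distinct, and they lie strictly between $0$ and $1/3$.
Both $\chi$ and $|\sigma|$ are homotopy invariants and are multiplicative in finite covers.
Since $M_k$ is aspherical, $|\sigma|/\chi$ depends only on the abstract commensurability class of $\Gamma_k$. So the four groups are pairwise noncommensurable.

Suppose that a finite-index subgroup of $\Gamma_k$ is isomorphic to a cocompact lattice of a linear reductive Lie group.
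It is torsion-free, so a finite cover of $M_k$ is homotopy equivalent to a closed locally symmetric space of nonpositive curvature, necessarily of dimension four.
If this space is complex hyperbolic, then $|\sigma|=\chi/3$.
Otherwise its universal cover is a product of real hyperbolic and Euclidean spaces. Each point of such a product is fixed by an orientation-reversing isometry, so the Pontryagin form vanishes and $\sigma=0$.
Both cases are impossible.
\end{proof}

For Corollary~\ref{cor:group}, we pair one of our groups with a Zariski-dense deformation of a real hyperbolic lattice.
Put $G=SO_0(4,2)$ and $H=SO_0(4,1)$, and let $\mu$ be a Cartan projection of $G$.

\begin{proof}[Proof of Corollary~\ref{cor:group}]
Let $\Gamma$ be the image of $\Gamma_9$ in $G$.
It acts properly discontinuously and cocompactly on $G/H$. By the sharpness theorem of Kassel--Tholozan \cite[Thm.~1.5]{KT}, there are $c,c'>0$ with
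\begin{equation}\label{eq:sharp}
\|\mu(\gamma)-\mu(h)\|\ge c\,\|\mu(\gamma)\|-c'\qquad(\gamma\in\Gamma,\ h\in H).
\end{equation}
Fix $\varepsilon>0$ with $\varepsilon<c(1-\varepsilon)$.
There is a torsion-free cocompact lattice $\Gamma'$ of $H$ with arbitrarily small deformations $\varphi\colon\Gamma'\to G$ whose images are Zariski-dense (\cite[proof of Cor.~1.2]{Kassel12}; see also \cite[Thm.~5.3]{KK}).
By \cite[Thm.~1.4]{Kassel12}, if the deformation is small enough, there is $c''\geq0$ with
\begin{equation}\label{eq:Kassel}
\|\mu(\varphi(\gamma'))-\mu(\gamma')\|\le\varepsilon\,\|\mu(\gamma')\|+c''\qquad(\gamma'\in\Gamma').
\end{equation}

Let $\Gamma\times\Gamma'$ act on $G$ by $g\mapsto\gamma g\,\varphi(\gamma')^{-1}$.
Suppose that $(\gamma,\gamma')$ moves some point of a given compact set into that set. Then $\|\mu(\gamma)-\mu(\varphi(\gamma'))\|\le r$, where $r$ depends only on the compact set.
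By \eqref{eq:Kassel} and \eqref{eq:sharp},
\begin{align*}
\|\mu(\gamma)\|&\ge(1-\varepsilon)\|\mu(\gamma')\|-r-c'',\\
c\,\|\mu(\gamma)\|&\le\varepsilon\,\|\mu(\gamma')\|+r+c'+c''.
\end{align*}
By the choice of $\varepsilon$, these inequalities bound $\|\mu(\gamma')\|$, and hence $\|\mu(\gamma)\|$.
So there are only finitely many such pairs, and the action is properly discontinuous. It is free because $\Gamma\times\Gamma'$ is torsion-free.

The group $\Gamma\times\Gamma'$ is the fundamental group of a closed aspherical $8$-manifold, and the Riemannian symmetric space of $G$ has dimension $8$.
The action is therefore cocompact by Kobayashi's criterion on cohomological dimension \cite[Cor.~5.5]{Kobayashi89}.
Finally, $\Gamma\times\varphi(\Gamma')$ is Zariski-dense in $G\times G$, since both factors are Zariski-dense in $G$.
\end{proof}

\end{document}
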